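\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bS}{{\bf S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ad}{\operatorname{Ad}}
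\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\nat}{\operatorname{nat}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title[Theta-lifting and the Langlands correspondence for nilpotent extensions]
{Theta-lifting and the Langlands correspondence for $\GL_n$ for nilpotent extensions of curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

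\begin{document}

\begin{abstract}
Let $C$ be an arbitrary nilpotent extension of a smooth projective curve over a finite field.
We prove that the entire space of automorphic functions $\cS(\GL_n(F)\backslash \GL_n(\A_C))$ is a direct sum of theta-lifts
of classical spaces of automorphic functions, and that the lifting functors are fully faithful and mutually orthogonal.
There is no restriction on $n$, on the length of the extension, or on the characteristic.
When the characteristic does not divide $n$, we deduce a Langlands correspondence for $C$.
The Hecke-finite automorphic representations whose Hecke eigenvalues do not vanish almost everywhere correspond bijectively to classes of triples consisting of a cover of $C$,
a regular Hecke character of this cover, and an irreducible $\ell$-adic representation attached to its reduction.
They occur with multiplicity one and are determined by their Hecke eigenvalues.
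\end{abstract}

\maketitle

\section{Introduction}

For a smooth projective curve $C_0$ over a finite field $k$, the cuspidal automorphic representations of $\GL_n$ occur with multiplicity one \cite{Sh},
and their Hecke eigenvalues are traces of Frobenius on irreducible $\ell$-adic representations \cite{Laf}.
In this paper we find the form that these theorems take when $C_0$ is replaced by a nilpotent extension $C$,
for example, by a smooth proper curve over a finite quotient of the ring of integers of a local field.

Automorphic functions on such $C$ were introduced by Braverman, Kazhdan and Polishchuk \cite{BKP}, as an approach to Hecke operators for curves over
non-archimedean local fields, whose spectrum one would like to describe by Galois data (see \cite{BK}, \cite{BKPW}).
So far the spectrum has been analyzed for square-zero extensions, where automorphic functions decompose according to coadjoint orbits.
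The group $\PGL_2$ is treated in \cite{BKP} (see \cite{KY} for the local picture).
Kazhdan and Polishchuk \cite{KP} showed that for $\SL_2$ and a curve over dual numbers, the summands attached to regular elliptic orbits are obtained by theta-lifting
from double coverings, and they computed Hecke eigenvalues on them.
Wong \cite{Wong} treated $\PGL_3$, as well as several families of orbits for other groups.
Here we describe the whole spectrum of $\GL_n$, for extensions of any length.

Let $F$ be the local ring of the general point of $C$. It is an Artinian ring whose residue field is $F_0=k(C_0)$.
Let $\A=\A_C$ be the ring of adeles of $C$, and let $\cS$ denote locally constant functions with compact support.
Our first main result (Theorem \ref{main-thm1}) is a decomposition
$$\cS(\GL_n(F)\backslash \GL_n(\A))\simeq\bigoplus_{\fd\in\cD}\Theta_{\fd}\bigl(\cS(\ov R^*\backslash \ov R_\A^*)\bigr),\qquad
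\Theta_\fd(\si)=\ind_{R_\A^*}^{\GL_n(\A)}(\om_\fd\ot\si).$$
Here each $\fd$ determines a subalgebra $R\sub M_n(F)$, with semisimple quotient $\ov R$, and a Heisenberg--Weil representation $\om_\fd$ of $R_\A^*$.
The group $\ov R^*$ is a product of groups $\GL_m(D)$, where $D$ is a division algebra over $F_0$, so the right-hand side involves only classical automorphic functions.
The map to the left-hand side multiplies such a function by a theta function and then sums over $R^*\backslash \GL_n(F)$.
The functors $\Theta_\fd$ are fully faithful and preserve irreducibility, and there are no nonzero morphisms between the images of two different functors.
Thus, every irreducible automorphic representation for $C$ is the lift of a unique classical cuspidal representation, and has the same multiplicity (Corollary \ref{mult-cor}).
We also show that Hecke-finite functions are cuspidal (Proposition \ref{HF-prop}). This is one implication of a conjecture recorded in \cite[Conj.\ 1.3(1)]{Wong},
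proved there for $\PGL_3$ and square-zero extensions.

Our second main result (Theorem \ref{main-thm2}) concerns the Hecke operators $T_x$ associated with simple divisors $x\sub C$.
We consider triples $(K,\chi,\rho)$, where $K$ is a local finite \'etale $F$-algebra of degree $n/m$, $\chi$ is a regular character of $K_\A^*/K^*$, and $\rho$ is an irreducible
$m$-dimensional $\ell$-adic representation of the Weil group of the residue field of $K$.
Such a triple plays the role of an irreducible $n$-dimensional Galois representation of $F$, induced from $\chi\ot\rho$.
We attach to it an admissible cuspidal automorphic representation of $\GL_n(\A)$, of multiplicity one.
For almost all $v\in C_0$ and all simple divisors $x$ at $v$, its $T_x$-eigenvalue is
$$q_v^{d/2}\sum_{w}\chi_w(t_x)\tr\rho(\Fr_w).$$
Here $t_x$ is a local equation of $x$, $w$ runs through the places of $K$ of degree one over $v$, and $d$ is an explicit integer.
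These eigenvalues determine the triple up to equivalence. If the characteristic does not divide $n$, we obtain in this way every Hecke-finite automorphic representation
whose eigenvalues do not vanish almost everywhere.

The first step of the proof is to iterate the orbit decomposition of \cite{BKP}, as was done for some nilpotent orbits in \cite{Wong}.
The point is that the stabilizers which arise are always unit groups of subalgebras defined over $F$, and that the orbits satisfy the Hasse principle.
Analogs of the first property underlie the results of Halasi \cite{Hal}, Boyarchenko \cite{Boy} and Andr\'e--Dias \cite{AD} on Gutkin's conjecture over finite and local fields.
Reduction to a Heisenberg group is the classical strategy of Mackey and Duflo \cite{Duf}, and induction from a Weil representation tensored with a representation of a reductive quotient
is familiar from the constructions of supercuspidal representations by Howe and Yu \cite{Yu}.
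In our situation there is no exponential map and no Levi decomposition, and inseparable extensions of $F_0$ occur.
We replace the exponential map by an elementary identity from algebraic $K$-theory,
and we use the computation of the metaplectic kernel \cite{PR} to show that no covering groups appear.

Here is the plan of the paper. In Sec.\ \ref{orbit-sec} we construct the iterated orbit decomposition.
In Sec.\ \ref{theta-sec} we construct $\om_\fd$ and prove the first main result.
In Sec.\ \ref{cover-sec} and Sec.\ \ref{norm-sec} we describe the summands associated with covers of $C$.
We compute spherical vectors and Hecke operators in Sec.\ \ref{sph-sec}, and prove the second main result in Sec.\ \ref{global-sec}.

\medskip

\noindent{\it Conventions.}
A nilpotent extension of $C_0$ is a Noetherian scheme $C$ without embedded points such that $C_{\rm red}=C_0$; it need not be defined over $k$.
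We denote by $p$ the characteristic of $k$, by $\fm$ the maximal ideal of $F$, and by $N$ the length of $F$.
Representations and characters of totally disconnected groups are complex and smooth, and $\ind$ is unnormalized compact induction. Ideals are two-sided.

\section{Orbit decomposition for nilpotent extensions}\label{orbit-sec}

\subsection{Recollections on adeles and induced representations}

For a closed point $v\in C_0$, let $\OO_v$ be the completed local ring of $C$, let $q_v$ be the order of its residue field, and let $F_v=\OO_v[1/t]$, where $t$ lifts a uniformizer.
The ring $\A$ is the restricted product of the $F_v$. We write $F_{0,v}$ and $\A_0$ for the corresponding objects for $C_0$.

For a finitely generated $F$-module $M$ we set $M_v=M\ot_F F_v$ and $M_\A=M\ot_F\A$.
A coherent sheaf with general stalk $M$ gives lattices in the $M_v$, which we call {\it standard}; for almost all $v$ they do not depend on the sheaf.
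The group $M_\A$ is the corresponding restricted product.
The functor $M\mapsto M_\A$ is exact and faithful, and it takes injections to closed embeddings and surjections to open maps.
By d\'evissage from the reduced case, $M$ is discrete and cocompact in $M_\A$, and $M_\A$ is an increasing union of compact open subgroups.

For a finite $F$-algebra $R$ (associative, with $F$ central) we denote by $J$ its radical, and we set
$$\ov R=R/J,\qquad G_R=R_\A^*,\qquad \cS(R)=\cS(R^*\backslash G_R).$$
If $I\sub J$ is an ideal, then $1+I_\A$ is a closed normal subgroup of $G_R$ with quotient $G_{R/I}$.
It is an increasing union of compact open subgroups, and it contains $1+I$ as a cocompact subgroup.
If $R'\sub R$ is a subalgebra, then $G_{R'}=G_R\cap R'_\A$, since the inverse of a unit is a polynomial in it.

Let $\Om$ be the space of rational differentials on $C_0$. A nontrivial character of $k$, composed with the sum of residues, gives a character $\psi$ of $\Om_\A/\Om$.
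For a finite-dimensional $F_0$-vector space $W$ we set $W^\vee=\Hom(W,\Om)$.
Then $\psi$ identifies $W^\vee_\A$ with the group of characters of $W_\A$, and $W^\vee$ with the group of characters of $W_\A/W$.

\begin{lemma}\label{pairing-lem}
Let $M$ and $W$ be finitely generated $F$-modules with $\fm W=0$. Let $c:M_\A\times W_\A\to U(1)$ be a continuous biadditive map, trivial on $M\times W$, such that
$c(\la a,y)=c(a,\la y)$ for $\la\in\A$. Then $c=\psi\circ B$ for a unique $F$-bilinear map $B:M\times W\to\Om$.
The left kernel of $c$ is $M'_\A$, where $M'$ is the left kernel of $B$.
\end{lemma}

\begin{proof}
For $a\in M$ and $y\in W$, the character $\la\mapsto c(a,\la y)$ of $\A$ factors through $\A_0/F_0$. So it equals $\psi(\la B(a,y))$ for a unique $B(a,y)\in\Om$.
The map $B$ is $F$-bilinear, and $c=\psi\circ B$ by biadditivity. The last assertion follows by tensoring the exact sequence $0\to M'\to M\to W^\vee$ with $\A$.
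\end{proof}

We need the following form of Mackey's theorem. We include the proof because adelic orbits need not be locally closed.

\begin{lemma}\label{Mackey-lem}
Let $G$ be a locally compact totally disconnected group, and let $U$ be a closed normal subgroup which is an increasing union of compact open subgroups.
Let $\chi$ be a character of $U$, with stabilizer $G_\chi$. Consider the functor $\tau\mapsto\ind_{G_\chi}^G\tau$ on representations of $G_\chi$ on which $U$ acts by $\chi$.

\noindent
(i) This functor is fully faithful, and every subrepresentation of $\ind\tau$ has the form $\ind\tau_1$ with $\tau_1\sub\tau$.

\noindent
(ii) There are no nonzero morphisms between representations obtained in this way from two characters that are not $G$-conjugate.
\end{lemma}

\begin{proof}
For a compact open subgroup $U_0\sub U$, let $e(U_0)$ be the projector onto the $\chi$-eigenspace of $U_0$.
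On $\ind\tau$ it is the multiplication by the characteristic function of the open and closed set
$$\{g\in G_\chi\backslash G \ |\ \chi(gug^{-1})=\chi(u)\text{ for all }u\in U_0\}.$$
As $U_0$ grows, these sets decrease to the base point. Since supports are compact, $\phi(1)=0$ if and only if $e(U_0)\phi=0$ for large $U_0$.
Hence any $G$-morphism $\alpha:\ind\tau\to\ind\tau'$ satisfies $(\alpha\phi)(1)=\alpha_0(\phi(1))$ for a unique $G_\chi$-morphism $\alpha_0:\tau\to\tau'$, and then $\alpha=\ind\alpha_0$.
If instead the source is obtained from a character not conjugate to $\chi$, the same compactness argument shows that each of its vectors is killed by some $e(U_0)$.
So $(\alpha\phi)(1)=0$ for all $\phi$, which proves (ii).

Let $\Pi\sub\ind\tau$ be a subrepresentation, and set $\tau_1=\{\phi(1)\ |\ \phi\in\Pi\}$. Then $\Pi\sub\ind\tau_1$.
For $\phi\in\ind\tau_1$ we have $e(U_0)\phi\in\Pi$ for large $U_0$. Translating, we cover the support of $\phi$ by finitely many open and closed sets whose characteristic functions $e_i$
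preserve $\Pi$ and satisfy $e_i\phi\in\Pi$. Since $\prod_i(1-e_i)\phi=0$, we get $\phi\in\Pi$.
\end{proof}

\subsection{Data and the commutator pairing}

A {\it datum} is a triple $\fd=(R,I,\theta)$, where $R$ is a finite $F$-algebra, $I\sub J$ is an ideal, and $\theta$ is a character of $1+I_\A$, trivial on $1+I$, such that
\begin{equation}\label{cyclic-eq}
\theta(1+ay)=\theta(1+ya)\quad\text{for }a\in R_\A,\ y\in I_\A.
\end{equation}
Such $\theta$ is unitary and invariant under conjugation by $G_R$. We extend it trivially to $R^*$ and set
$$\cS(\fd)=\ind_{R^*(1+I_\A)}^{G_R}\theta.$$
We will use the following identities, which hold in any ring:
\begin{equation}\label{DS-eq}
(1+ay)(1+a'y)=1+a''y,\quad (1+ya)(1+ya')=1+ya'',\quad\text{where } a''=a+a'+aya'.
\end{equation}
Consider the ideal $Z=\{y\in J\ |\ Jy+yJ\sub I\}$. Note that $\fm Z\sub I$. For $x\in J_\A$ and $y\in Z_\A$ we set
$$\lan x,y\ran=\theta(1+xy)\,\theta(1+yx)^{-1}.$$

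\begin{lemma}\label{comm-lem}
(i) One has $\lan x,y\ran=\psi(b(x,y))$ for an $F$-bilinear map $b:J/I\times Z/I\to\Om$. It is alternating on $Z/I$, and
\begin{equation}\label{inv-eq}
b(axa',y)=b(x,a'ya)\quad\text{for }a,a'\in R.
\end{equation}

\noindent
(ii) For $x,y\in Z_\A$, the value of $\theta$ on the commutator of $1+x$ and $1+y$ is $\lan x,y\ran$.

\noindent
(iii) The set $I^+=\{y\in Z\ |\ b(Z,y)=0\}$ is an ideal. If $I^+=I$, then $J^2\sub I$ and $b$ is a symplectic form on $J/I$.
\end{lemma}

\begin{proof}
(i) By \eqref{DS-eq}, we have
$$\lan x+x'+xyx',y\ran=\lan x,y\ran\lan x',y\ran,\qquad \lan x,y+y'+yxy'\ran=\lan x,y\ran\lan x,y'\ran.$$
By \eqref{cyclic-eq}, the symbol equals $1$ if one of its arguments is in $I_\A$.
As $x'$ runs through $I_\A$, the element $x+(1+xy)x'$ runs through $x+I_\A$. So $\lan x,y\ran$ depends only on the class of $x$ modulo $I_\A$, and similarly for $y$.
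Since $xyx'$ and $yxy'$ always lie in $I_\A$, the symbol is biadditive, and Lemma \ref{pairing-lem} gives $b$.
It is alternating because $\lan\la y,y\ran=1$ for $\la\in\A$.
Finally, $xy$ and $yx$ lie in $I_\A$, so \eqref{cyclic-eq} gives $\lan xa,y\ran=\lan x,ay\ran$ and $\lan ax,y\ran=\lan x,ya\ran$.

\noindent
(ii) The group $(1+Z_\A)/(1+I_\A)$ is commutative and $\theta$ is invariant, so the value in question depends only on $x$ and $y$ modulo $I_\A$.
Set $g=1+(1+y)x$ and $h=1+yg$. These elements are congruent to $1+x$ and $1+y$ modulo $I_\A$.
We have $h=(1+y)(1+yx)$ and $ghg^{-1}=1+gy=(1+y)(1+xy)$, which gives the assertion.

\noindent
(iii) The first assertion follows from \eqref{inv-eq}, which also shows that $b(J^2,Z)=0$.
Suppose $J^2\not\sub I$, and let $i\ge2$ be maximal with $J^i\not\sub I$. Then $J^i\sub Z\cap J^2\sub I^+$, so $I^+\ne I$.
Thus, if $I^+=I$, then $Z=J$ and $b$ is nondegenerate.
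\end{proof}

We say that $\fd$ is {\it terminal} if $I^+=I$.

\subsection{Iterated orbit decomposition}

Assume that $\fd$ is not terminal, and set $W=I^+/I$. Let $X$ be the set of characters of $1+I^+_\A$ extending $\theta$, and let $X_F\sub X$ consist of those trivial on $1+I^+$.
By Lemma \ref{comm-lem}(ii), the group $(1+I^+_\A)/\ker\theta$ is commutative. So the character $\theta$ of the closed subgroup $(1+I^+)(1+I_\A)$ extends to $1+I^+_\A$.
Thus, $X$ is a torsor over $W^\vee_\A$ and $X_F$ is a torsor over $W^\vee$.

\begin{prop}\label{step-prop}
(i) For $\theta'\in X_F$, the stabilizer of $\theta'$ in $G_R$ is $G_{R'}$ for a subalgebra $R'\sub R$, and $\fd'=(R',I^+,\theta')$ is a datum.

\noindent
(ii) If two elements of $X_F$ are conjugate under $G_R$, then they are conjugate under $R^*$.

\noindent
(iii) The maps $\phi\mapsto \bigl(g\mapsto\sum_{\ga\in R'^*\backslash R^*}\phi(\ga g)\bigr)$ give an isomorphism
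$$\bigoplus_{\theta'\in X_F/R^*}\ind_{G_{R'}}^{G_R}\cS(\fd')=\bigoplus_{\theta'\in X_F/R^*}\ind_{R'^*(1+I^+_\A)}^{G_R}\theta'\ \xrightarrow{\ \sim\ }\ \cS(\fd).$$
\end{prop}

\begin{proof}
For $\theta_1,\theta_2\in X_F$, consider the function
$$c(a,y)=\theta_1(1+ay)\,\theta_2(1+ya)^{-1},\qquad a\in R_\A,\ y\in I^+_\A.$$
It equals $1$ if $y\in I_\A$, by \eqref{cyclic-eq}. It also equals $1$ if $a\in I^+_\A$, since then it is $\lan a,y\ran$.
As in the proof of Lemma \ref{comm-lem}(i), the identities \eqref{DS-eq} now show that $c$ descends to $(R/I^+)_\A\times W_\A$.
They also show that $c$ is biadditive, because $aya'\in I^+_\A$ and $yay'\in I_\A$. By Lemma \ref{pairing-lem},
\begin{equation}\label{B-eq}
\theta_1(1+ay)\,\theta_2(1+ya)^{-1}=\psi(B(a,y))
\end{equation}
for an $F$-bilinear map $B:R\times W\to\Om$. Let $R(\theta_1,\theta_2)\sub R$ be the left kernel of $B$.
A unit $g\in G_R$ lies in $R(\theta_1,\theta_2)_\A$ if and only if $\theta_1(gug^{-1})=\theta_2(u)$ for all $u\in1+I^+_\A$.

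\noindent
(i) Set $R'=R(\theta',\theta')$. It contains $F$ and $I^+$. It is a subalgebra, since for $a,a'\in R'$ we have $\theta'(1+aa'y)=\theta'(1+a'ya)=\theta'(1+yaa')$.
Condition \eqref{cyclic-eq} for $\fd'$ holds by the definition of $R'$.

\noindent
(ii) Consider the determinant of left multiplication on $\ov R$ as a polynomial function on the image of $R(\theta_1,\theta_2)$ in $\ov R$.
If $R(\theta_1,\theta_2)_\A$ contains a unit, this polynomial is nonzero. Since $F_0$ is infinite, $R(\theta_1,\theta_2)$ then contains a unit.

\noindent
(iii) Set $P=R^*(1+I^+_\A)$. Restriction to $1+I^+_\A$ and Fourier expansion on the compact group $W_\A/W$ show that $\ind_{R^*(1+I_\A)}^P\theta$ has $X_F$ as a basis.
The group $R^*$ permutes this basis, and $1+I_\A^+$ acts on the vector $\theta'$ by the character $\theta'$.
Hence this representation is the direct sum of the $\ind_{R'^*(1+I^+_\A)}^P\theta'$. It remains to induce from $P$ to $G_R$.
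\end{proof}

We call $\fd'$ a {\it successor} of $\fd$. A {\it chain} is a sequence of data starting with $(M_n(F),0,1)$, in which each datum is a successor of the previous one.
The length of $R/I$ drops at each step, so chains have bounded length.
A {\it leaf} is a terminal datum together with a chain ending with it.

The group $\GL_n(F)$ acts on chains by conjugation, and the stabilizer of a chain ending with $(R,I,\theta)$ is $R^*$.
Choosing representatives for $X_F/R^*$ at every step, we get a set $\cD$ of representatives for the conjugacy classes of leaves.

\begin{cor}\label{leaf-cor}
One has
$$\cS(\GL_n(F)\backslash\GL_n(\A))\simeq\bigoplus_{\fd=(R,I,\theta)\in\cD}\ind_{G_R}^{\GL_n(\A)}\cS(\fd).$$
On representations of $G_R$ on which $1+I_\A$ acts by $\theta$, the functor $\ind_{G_R}^{\GL_n(\A)}$ has the properties stated in Lemma \ref{Mackey-lem}(i).
There are no nonzero morphisms between the images of the functors associated with different $\fd\in\cD$.
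\end{cor}

\begin{proof}
Apply Proposition \ref{step-prop}(i),(iii) and Lemma \ref{Mackey-lem}(i) along the chains.
For the last assertion, full faithfulness lets us pass to the last common member of the two chains. There we use Proposition \ref{step-prop}(ii) and Lemma \ref{Mackey-lem}(ii).
\end{proof}

\section{Theta correspondence for a nilpotent extension}\label{theta-sec}

\subsection{Heisenberg representations}\label{Heis-sec}

We recall some facts from \cite{Weil}, in a form valid in every characteristic.
Let $V$ be an $F_0$-vector space with an $\Om$-valued symplectic form $b$.
By a {\it Heisenberg group over} $V$ we mean a topological central extension $H$ of $V_\A$ by $U(1)$, with commutator pairing $\psi\circ b$, together with a splitting over $V$.
We only consider representations of $H$ on which $U(1)$ acts by the identity character, and which are smooth, i.e., each vector is fixed by a continuous lifting of an open subgroup of $V_\A$.

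Let $\om_H$ be the representation by right translations on smooth functions on $H$ such that $f(z\ga h)=zf(h)$ for $z\in U(1)$, $\ga\in V$.
It is unitary, and it has the functional $\ev(f)=f(1)$.
Choose a compact open subgroup $\Lambda\sub V_\A$ equal to its orthogonal, and a continuous lifting of $\Lambda$ to $H$.
The group $V_\A/\Lambda$ permutes the characters of $\Lambda$ simply transitively, so every representation of $H$ is induced from its $\Lambda$-invariants.
Since $V$ is its own orthogonal, $\om_H^\Lambda$ is one-dimensional.
This gives the Stone--von Neumann theorem: $\om_H$ is irreducible and admissible, and every representation of $H$ is a multiple of it.
An orthogonal decomposition of $V$ gives a decomposition of $(\om_H,\ev)$ into a tensor product.

Suppose $V_\A=V'\oplus V_+\oplus V_-$, where the closed subgroups $V_\pm$ are isotropic, orthogonal to $V'$, and equipped with continuous liftings to $H$.
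Then $\om_H\simeq\om'\ot\cS(V_-)$, where $\om'$ is the irreducible representation of the preimage of $V'$.
Let $\alpha$ be an automorphism of $H$ which is the identity on this preimage and preserves the liftings of $V_\pm$. It is implemented by the {\it natural operator}
$$\nat(\alpha):u\ot\phi\mapsto c\cdot u\ot(\phi\circ\alpha^{-1}),$$
where $c>0$ is chosen to make the operator unitary.
These operators are multiplicative in $\alpha$, and by the Fourier transform they do not change if we interchange $V_+$ and $V_-$.
If the decomposition is defined over $F_0$, the liftings agree with the splitting over $V$, and $\alpha$ preserves $V$, then $\nat(\alpha)$ preserves $\ev$.
Indeed, on $\cS(V_-)$ this functional is the sum over rational points, and $c=1$ by the product formula.

\subsection{Extension to the group of units}

Let $\fd=(R,I,\theta)$ be a terminal datum, and set $V=J/I$.
By Lemma \ref{comm-lem}, the push-out $H$ of $1+J_\A$ with respect to $\theta$ is a Heisenberg group over $V$, the splitting being given by $1+J$.
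The group $G_R$ acts on $H$ by conjugation.

An idempotent $e\in R_\A$ gives a decomposition as in Sec.\ \ref{Heis-sec}, with
\begin{equation}\label{idem-eq}
V_+=eV_\A(1-e),\quad V_-=(1-e)V_\A e,\quad V'=eV_\A e\oplus(1-e)V_\A(1-e).
\end{equation}
The orthogonality relations follow from \eqref{inv-eq}. The liftings are the images of $1+eJ_\A(1-e)$ and $1+(1-e)J_\A e$; note that by \eqref{cyclic-eq},
$\theta$ is trivial on the intersections of these groups with $1+I_\A$.

\begin{prop}\label{ext-prop}
The representation $\om_H$ of $1+J_\A$ extends to a smooth unitary representation $\om_\fd$ of $G_R$ such that $\ev$ is $R^*$-invariant.
\end{prop}

Such an extension is unique up to a unitary character of $\ov R^*\backslash G_{\ov R}$. In the proof we use the following known results.

\smallskip

\noindent
(a) (\cite[Thm.\ 2.1]{Swan}, \cite[Thm.\ 1.15]{Ol}) For a nilpotent ideal $\cI$ in a ring $\cR$, the group $K_1(\cR,\cI)$ is the quotient of $1+\cI$ by the elements
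$(1+ay)(1+ya)^{-1}$, where $a\in\cR$, $y\in\cI$. Thus, a character $\theta$ satisfying \eqref{cyclic-eq} gives a character $\theta_r$ of $1+M_r(\cI)$, again satisfying \eqref{cyclic-eq}.
In terms of the Gauss decomposition, $\theta_r(u_-\diag(d_i)u_+)=\prod_i\theta(d_i)$.

\smallskip

\noindent
(b) (\cite{Moore}) Let $F'$ be a non-archimedean local field, and let $r\ge3$. A topological central extension of $\SL_r(F')$ by $U(1)$ is determined by the commutators $c(a,a')$ of liftings of
$\diag(a,a^{-1},1,\ldots,1)$ and $\diag(a',1,a'^{-1},1,\ldots,1)$. The function $c$ is the composition of the norm residue symbol with a character of the group of roots of unity in $F'$.
In characteristic $p$ it therefore has order prime to $p$.

\smallskip

\noindent
(c) Let $D$ be a central division algebra over a global function field $F_1$, and let $\bS=\SL_r(D)$, $r\ge 3$, be the algebraic group of elements of reduced norm $1$.
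The groups $\bS(F_1)$ and $\bS(F_{1,w})$ are perfect (the theorems of Wang and Nakayama--Matsushima).
For any place $w$, a topological central extension by $U(1)$ of the group of adelic points of $\bS$ away from $w$ splits if it splits over $\bS(F_1)$
(a special case of \cite[Main Theorem]{PR}).

\begin{proof}[Proof of Proposition \ref{ext-prop}]
{\it Step 1.} Let $\wt G$ be the group of pairs $(g,\Phi)$, where $g\in G_R$ and $\Phi$ is a unitary operator on $\om_H$ implementing the action of $g$ on $H$.
We use the strong topology on operators. By the Stone--von Neumann theorem, $\wt G$ is a central extension of $G_R$ by $U(1)$.
Since $\Lambda$ is compact, the stabilizer in $G_R$ of its lifting is open. This stabilizer acts smoothly on $\om_H$ by the operators fixing $\om_H^\Lambda$.
Thus, $\wt G$ splits over an open subgroup.

The group $1+J_\A$ embeds into $\wt G$ as a closed normal subgroup, and the quotient $E$ is a central extension of $G_{\ov R}$.
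We lift $\ga\in R^*$ to $\wt G$ by the operator $f\mapsto (h\mapsto f(\ga^{-1}h\ga))$, which is the unique lifting preserving $\ev$.
The two liftings agree on $1+J$, so $E$ is split over $\ov R^*$.
It suffices to find a continuous character $\la$ of $E$ which is the identity on $U(1)$ and is trivial on $\ov R^*$: we can then set $\om_\fd(g)=\la(g,\Phi)^{-1}\Phi$.

\smallskip

\noindent
{\it Step 2.} By (a), we have a datum $(M_3(R),M_3(I),\theta_3)$. Its form on $M_3(V)$ is $\sum_{i,j}b(x_{ij},y_{ji})$, so it is terminal.
Let $E_3$ be the corresponding central extension of $\GL_3(\ov R_\A)$.
Decompose $M_3(V)$ into its diagonal, upper triangular and lower triangular parts, and lift the last two by unitriangular matrices.
Then the operators $\Phi_1\ot\Phi_2\ot\Phi_3\ot\nat(\diag(g_1,g_2,g_3))$, where the last factor acts on the off-diagonal part, define a continuous homomorphism
\begin{equation}\label{block-eq}
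E\times E\times E\to E_3.
\end{equation}
It covers the embedding of diagonal matrices, is the identity on each copy of $U(1)$, and is compatible with the splittings over rational points.
Hence it is enough to construct $\la$ for $E_3$.

\smallskip

\noindent
{\it Step 3.} Let $M_m(D)$ be a simple factor of $\ov R$, with center $F_1$, and let $\bS=\SL_{3m}(D)$. We claim that $E_3$ splits over the adelic points of $\bS$.

Infinitely many $v$ split completely in the maximal separable subextension of $F_1/F_0$.
So we can choose a place $w|v$ of $F_1$ such that $D$ splits at $w$ and $F_{1,w}/F_{0,v}$ is purely inseparable.
Let $\ov e$ be an idempotent of rank one in the matrix algebra $M_m(D_w)$, and lift it to an idempotent $e\in R_v\sub R_\A$.
For $a,a'\in F_{1,w}^*$, let $c(a,a')$ be the commutator in $E$ of liftings of $a\ov e+1-\ov e$ and $a'\ov e+1-\ov e$.
By \eqref{block-eq}, this is the function attached in (b) to the restriction of $E_3$ to $\bS(F_{1,w})$.

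For $a\in F_v^*$, conjugation by $ae+1-e$ is the identity on $1+eJ_\A e$ and on $1+(1-e)J_\A(1-e)$, and it preserves the liftings of $V_\pm$ in \eqref{idem-eq}.
So these elements are implemented by natural operators, which commute. Hence $c$ is trivial on $F_{0,v}^*\times F_{0,v}^*$.
Since $c$ is bimultiplicative and $F_{1,w}^{p^i}\sub F_{0,v}$ for some $i$, the order of $c$ is a power of $p$.
By (b), $c=1$ and $E_3$ splits over $\bS(F_{1,w})$.

The latter group is perfect, so its lifting commutes with the preimage of the adelic points of $\bS$ away from $w$.
Dividing the preimage of the whole adelic group by this lifting, we get an extension to which (c) applies. This proves the claim.

\smallskip

\noindent
{\it Step 4.} Let $S\sub\GL_3(\ov R_\A)$ be the product of these adelic groups over all simple factors of $\ov R$.
It has a dense perfect subgroup, so the splittings of Step 3 combine into a unique continuous splitting over $S$, whose image is normal in $E_3$.
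On the rational points of $S$, which form a perfect group, it agrees with the splitting of Step 1.

Via the reduced norms, $E_3/S$ is a central extension of the product of the idele groups of the centers $F_1$.
Each factor in \eqref{block-eq} maps onto $E_3/S$, and different factors commute. Hence $E_3/S$ is commutative.
The image of $\GL_3(\ov R)$ in $E_3/S$ maps injectively to the principal ideles, so it is discrete and meets $U(1)$ trivially.
Now $\la$ exists by Pontryagin duality.
\end{proof}

\subsection{Decomposition of the space of automorphic functions}

For each leaf $\fd$ we choose $\om_\fd$. For a representation $\si$ of $G_{\ov R}$ we set
$$\Theta_\fd(\si)=\ind_{G_R}^{\GL_n(\A)}(\om_\fd\ot\si).$$
Denoting by $\ev$ also the evaluation at $1$ on $\cS(\ov R)$, we define the {\it theta-lifting operator}
$$\kappa_\fd:\Theta_\fd(\cS(\ov R))\to\cS(\GL_n(F)\backslash\GL_n(\A)),\qquad
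\kappa_\fd(\phi)(g)=\sum_{\ga\in R^*\backslash\GL_n(F)}(\ev\ot\ev)(\phi(\ga g)).$$
Write $\ov R=\prod_iM_{m_i}(D_i)$. Every simple $R$-module is a composition factor of $F_0^n$, so
\begin{equation}\label{size-eq}
\sum_i m_i[D_i:F_0]\le n.
\end{equation}

\begin{theorem}\label{main-thm1}
Let $C$ be any nilpotent extension of $C_0$, and let $n\ge1$.

\noindent
(i) The operators $\kappa_\fd$ give an isomorphism of $\GL_n(\A)$-representations
$$\bigoplus_{\fd\in\cD}\Theta_\fd(\cS(\ov R))\ \xrightarrow{\ \sim\ }\ \cS(\GL_n(F)\backslash\GL_n(\A)).$$

\noindent
(ii) Each functor $\Theta_\fd$ is exact and fully faithful, and every subrepresentation of $\Theta_\fd(\si)$ has the form $\Theta_\fd(\si_1)$ with $\si_1\sub\si$.
In particular, $\Theta_\fd$ preserves irreducibility.

\noindent
(iii) For distinct $\fd,\fd'\in\cD$ and any $\si,\si'$, one has $\Hom(\Theta_\fd(\si),\Theta_{\fd'}(\si'))=0$.
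\end{theorem}

\begin{proof}
Set $P=R^*(1+J_\A)$. Restriction of functions to $1+J_\A$ identifies $\ind_{R^*(1+I_\A)}^P\theta$ with $\om_H$, and $R^*$ acts on it preserving $\ev$.
So this representation is $\om_\fd|_P$, and
$$\cS(\fd)\simeq\ind_P^{G_R}(\om_\fd|_P)\simeq\om_\fd\ot\ind_P^{G_R}1=\om_\fd\ot\cS(\ov R).$$
By the Stone--von Neumann theorem, $\si\mapsto\om_\fd\ot\si$ is an equivalence from representations of $G_{\ov R}$ to representations of $G_R$ on which $1+I_\A$ acts by $\theta$.
Its inverse is $\Hom_{1+J_\A}(\om_\fd,\cdot)$. All the assertions now follow from Corollary \ref{leaf-cor}.
\end{proof}

For a unitary character $\xi$ of $\A^*/F^*$, let $\cS_\xi$ be the space of smooth functions on $\GL_n(F)\backslash\GL_n(\A)$ with central character $\xi$ and with compact support modulo the center.
By an {\it automorphic representation} we will mean an irreducible subrepresentation of some $\cS_\xi$.

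\begin{cor}\label{mult-cor}
Up to isomorphism, the automorphic representations are exactly the $\Theta_\fd(\si)$, where $\fd\in\cD$ is such that $\ov R=M_m(D)$ is simple, and $\si$ is a unitary cuspidal
automorphic representation of $\GL_m(D_\A)$. The pair $(\fd,\si)$ is uniquely determined, and the multiplicity of $\Theta_\fd(\si)$ in $\cS_\xi$ equals the multiplicity of $\si$ in the space of cusp forms.
It equals $1$ if $D$ is commutative or $m=1$; in particular, it is always $1$ for $n\le7$.
\end{cor}

\begin{proof}
The space $\cS_\xi$ is the largest quotient of $\cS(\GL_n(F)\backslash\GL_n(\A))$ on which $\A^*$ acts by $\xi$.
The group $\A^*$ acts on $\om_\fd$ by a unitary character $\xi_\fd$. So $\cS_\xi$ is the direct sum of the $\Theta_\fd(\cS(\ov R)_{\xi/\xi_\fd})$, where the subscript denotes the analogous quotient.
An irreducible subrepresentation of $\cS(\ov R)_{\xi/\xi_\fd}$ has a central character, which is compatible with compact support modulo $\A_0^*$ only if $\ov R$ is simple.
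In that case it is classical that the irreducible subrepresentations are precisely the cuspidal ones. Now apply Theorem \ref{main-thm1}(ii),(iii).
Multiplicity one is proved in \cite{Sh} for commutative $D$, and in \cite{BR} for $m=1$. In the remaining case \eqref{size-eq} gives $n\ge8$.
\end{proof}

\begin{remark}
Noncommutative $D$ do occur. Let $F=F_0[\eps_1,\eps_2]/(\eps_1,\eps_2)^2$.
The successors of $(M_n(F),0,1)$ then correspond to pairs of matrices over $F_0$, and $R'$ is the preimage of their common centralizer.
A central division algebra $D$ is generated by two elements, so this centralizer can be $M_m(D)$, and then the successor is terminal.
Thus, multiplicity one for all $n$ and $C$ is equivalent to multiplicity one for cusp forms on all the groups $\GL_m(D)$ over function fields.
We do not know a reference for the latter statement in this generality, and we do not use it below.
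\end{remark}

Let $\cK\sub\GL_n(\A)$ be a compact open subgroup. A function $f\in\cS_\xi^\cK$ is {\it Hecke-finite} if it generates a finite-dimensional module over the Hecke algebra of $\cK$.
An automorphic representation $\Pi$ is {\it Hecke-finite} if $0<\dim\Pi^\cK<\infty$ for some $\cK$. We set $\cK_v=\GL_n(\OO_v)$.

\begin{prop}\label{HF-prop}
A Hecke-finite function lies in a finite sum of Hecke-finite automorphic representations, so it is a finite sum of theta-lifts of classical cusp forms. Moreover, it is cuspidal.
\end{prop}

\begin{proof}
The finite-dimensional Hecke module $M$ generated by our function is unitary, so it is a sum of simple modules $M_i$.
Let $\Pi_i$ be the representation generated by $M_i$, so that $\Pi_i^\cK=M_i$.
A proper subrepresentation of $\Pi_i$ has no $\cK$-invariants. Hence it is orthogonal to $M_i$, and therefore to $\Pi_i$. So $\Pi_i$ is irreducible.

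For cuspidality we adapt the classical argument. Let $U$ be the unipotent radical of the standard parabolic subgroup of type $(n_1,n_2)$, and let $f_U$ be the constant term of $f\in M$.
For $g\in\GL_n(\A)$ set $h(g)=|\det g_1|^{n_2}|\det g_2|^{-n_1}$, where $(g_1,g_2)$ is the Levi component in the Iwasawa decomposition of the reduction of $g$.
The function $h$ takes values in the powers of $p$, and it is bounded above on the supports of all $f\in M$, hence on the supports of all $f_U$.
Suppose some $f_U$ is nonzero, and choose $f\in M$ and $g$ with $f_U(g)\ne0$ and $h(g)$ maximal.

Choose $v$ such that $\cK_v$ is a direct factor of $\cK$ and $g_v\in\cK_v$; we can assume $g_v=1$.
Let $a=\diag(t,\ldots,t,1,\ldots,1)\in\GL_n(F_v)$, with $n_1$ entries $t$, and let $T$ be the Hecke operator of $\cK_va\cK_v$.
Then
$$0=(Tf)_U(ga^{-1})=\sum_{a'\in\cK_va\cK_v/\cK_v}f_U(ga^{-1}a').$$
We have $h(a')\ge h(a)$, with equality exactly when the lattice $a'\OO_v^n$ projects onto $\OO_v^{n_2}$, that is, when $a'\in U(\OO_v)a\cK_v$.
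The corresponding terms equal $f_U(g)$, and the other terms vanish by maximality. This is a contradiction.
\end{proof}

\section{Langlands correspondence for a nilpotent extension}

\subsection{Correspondence between leaves and covers}\label{cover-sec}

A {\it cover} is a local finite \'etale $F$-algebra $K$. Passing to the residue field $K_0$ gives an equivalence between covers and finite separable extensions of $F_0$.
Let $X(K)$ be the group of characters of $1+\fm K_\A$ trivial on $1+\fm K$.
We call $\chi\in X(K)$ {\it regular} if it is not of the form $\chi'\circ\Nm_{K/K'}$ for a cover $K'\subsetneq K$ and $\chi'\in X(K')$.
We call a leaf {\it spectral} if $\ov R=M_m(K_0)$, where $K_0/F_0$ is a separable field extension of degree $n/m$.

A cover $K$ of degree $n/m$ embeds into $M_n(F)$, uniquely up to conjugation, and its centralizer is $L\simeq M_m(K)$.
Fix $z\in K^*$ whose reduction generates $K_0$ over $F_0$.
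The diagonal is a connected component of $\operatorname{Spec}(K\ot_FK)$, so every $K\ot_FK$-module decomposes canonically as $M=M^0\oplus M^1$.
Here $\Ad(z)=z\ot z^{-1}$ is the identity on $M^0$, and $\Ad(z)-1$ is invertible on $M^1$. For a $K$-subbimodule $M\sub M_n(F)$ we have $M^0=M\cap L$.

Let $K\sub M_n(F)$ and $\chi\in X(K)$. We say that a member $(R,I,\theta)$ of a chain is {\it adapted} to $(K,\chi)$ if $L\sub R$ and $\theta=\chi\circ\det_K$ on $1+(I\cap L)_\A$.
Then all the previous members of the chain are also adapted.

\begin{lemma}\label{adapted-lem}
There is exactly one leaf adapted to $(K,\chi)$.
\end{lemma}

\begin{proof}
We have to show that an adapted datum which is not terminal has a unique adapted successor.
Let $Y\sub X$ consist of the characters equal to $\chi\circ\det_K$ on $1+(I^+\cap L)_\A$.
The decomposition $W=W^0\oplus W^1$ shows that $Y$ is a torsor over $(W^1)^\vee_\A$, and that $Y\cap X_F$ is a torsor over $(W^1)^\vee$.
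Since $\Ad(z)-1$ is invertible on $W^1$, the element $z$ has a unique fixed point $\theta'$ in $Y$, and this point lies in $X_F$.
The group $L^*$ preserves $Y$ and commutes with $z$, so it fixes $\theta'$. As $L$ is spanned by its units, the successor given by $\theta'$ is adapted.
Conversely, the character of any adapted successor lies in $Y$ and is fixed by $z$.
\end{proof}

\begin{prop}\label{cover-prop}
Passing to the adapted leaf gives a bijection from the isomorphism classes of pairs $(K,\chi)$, with $[K:F]$ dividing $n$ and $\chi\in X(K)$ regular, to the conjugacy classes of spectral leaves.
For such a pair, $\ov R=L/\fm L$, and the pair has no nontrivial automorphisms.
\end{prop}

\begin{proof}
We start with an observation. Suppose that a leaf contains a cover $K'\sub R$, with centralizer $L'$, and that the image of $R$ in $M_n(F_0)$ is $L'/\fm L'$.
We claim that the leaf is adapted to $(K',\chi')$ for a unique $\chi'$.
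Indeed, taking diagonal components of $K'$-bimodules, we see that $R\cap L'$ maps onto $L'/\fm L'$, so $L'\sub R$.
Since $\fm$ is central, it lies in the kernel of $b$, so $\fm\sub I$ and $I\cap L'=\fm L'$.
Applying \eqref{cyclic-eq} to matrix units of $L'$, we see that $\theta$ is trivial on elementary matrices and is given by the same character $\chi'$ at all diagonal positions.
By the Gauss decomposition, $\theta=\chi'\circ\det_{K'}$ on $1+\fm L'_\A$.

Consider the leaf adapted to a pair $(K,\chi)$ with $\chi$ regular.
Since $L\sub R$, the $R$-module $F_0^n$ is simple, and its commutant is a subfield $K'_0\sub K_0$. So the image of $R$ in $M_n(F_0)$ is the centralizer of $K'_0$, and it is identified with $\ov R$.
The observation, applied to the corresponding cover $K'\sub K$, gives $\chi=\chi'\circ\Nm_{K/K'}$. Hence $K'=K$ and the leaf is spectral.

Conversely, consider a spectral leaf. For dimension reasons $F_0^n$ is a simple $R$-module, so $\ov R$ is the image of $R$ in $M_n(F_0)$.
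Lift a generator of $K_0$ to $R$. It generates a commutative Artinian local ring with residue field $K_0$, which contains a cover $K$ lifting $K_0$ by Hensel's lemma.
By the observation, the leaf is adapted to $(K,\chi)$ for a unique $\chi$.
Suppose $\chi=\chi'\circ\Nm_{K/K'}$. The leaf adapted to $(K',\chi')$ is also adapted to $(K,\chi)$, so it is our leaf, by Lemma \ref{adapted-lem}.
Then $R$ contains the centralizer of $K'$, which forces $K'=K$. Thus, $\chi$ is regular.
Two liftings $i_1,i_2:K\to R$ are conjugate by $\sum_j i_2(x_j)i_1(y_j)\in1+J$, where $\sum_j x_j\ot y_j$ is the diagonal idempotent.
So the leaf determines the isomorphism class of $(K,\chi)$, and the two constructions are mutually inverse.

Finally, an automorphism of $(K,\chi)$ is induced by some $g\in\GL_n(F)$. By Lemma \ref{adapted-lem}, $g$ fixes the leaf, so $g\in R^*$.
Hence $g$ acts trivially on the center $K_0$ of $\ov R$, and therefore on $K$.
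\end{proof}

\subsection{Normalization of the Weil representation}\label{norm-sec}

From now on $\chi$ denotes a unitary character of $K_\A^*/K^*$ whose restriction to $1+\fm K_\A$ is regular; we also call such $\chi$ regular.
Let $\fd$ be the corresponding spectral leaf. Let $e\in L=M_m(K)$ be the first diagonal matrix unit, and set $\delta(a)=ae+1-e$ for $a\in K_\A^*$.

A place $w|v$ of $K$ has {\it degree one} if $K_w=F_v$. In this case the $w$-component $e_w$ of $e$ is an idempotent of rank one in $M_n(F_v)$.
For $a\in K_w^*$ we have the natural operator $\nat(\delta(a))$, defined using the decomposition \eqref{idem-eq} for $e_w$.

\begin{prop}\label{norm-prop}
There is a unique choice $\om_\chi$ of $\om_\fd$ such that
$$\om_\chi(\delta(a))=\chi_w(a)\nat(\delta(a))$$
for all places $w$ of degree one and all $a\in K_w^*$.
\end{prop}

We first treat the basic case, using the Weil representation of $\SL_2$.

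\begin{lemma}\label{torus-lem}
Let $Q^+/F_0$ be a finite separable field extension, and let $Q$ be a quadratic \'etale $Q^+$-algebra with involution $*$.
Equip $Q$ with the trace to $F_0$ of a $Q^+$-bilinear symplectic form with values in $Q^+\ot\Om$.
Then there is a Heisenberg group $H_Q$ over $Q$ and a unitary representation of $Q_\A^*$ on $\om_{H_Q}$ with the following properties.
It normalizes $H_Q$, with $\alpha$ acting on $Q_\A$ by $\alpha/\alpha^*$; the group $Q^*$ preserves $\ev$; and at the places of $Q^+$ that split in $Q$ it is given by natural operators.
\end{lemma}

\begin{proof}
If $Q=Q^+\times Q^+$, we take the natural operators on $\cS(Q^+_\A)$. Let $Q$ be a field.
The group of pairs $(g,\alpha)\in\GL_2(Q^+_\A)\times Q_\A^*$ with $\det g=\Nm\alpha$ acts on $\cS(Q_\A)$ as follows \cite[Props.\ 1.3, 1.5]{JL}:
the subgroup $\SL_2$ acts by the Weil representation of the norm form, and $(\diag(\Nm\alpha,1),\alpha)$ acts by $\phi(x)\mapsto|\alpha|^{1/2}\phi(\alpha x)$.
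This action normalizes the Heisenberg group over $(Q^+)^2\ot_{Q^+}Q$, and induces $g\ot\alpha^{-1}$ on the underlying space. Rational points preserve the functional $\sum_{x\in Q}\phi(x)$.
At a split place, a partial Fourier transform turns this action into the action by natural operators \cite[Prop.\ 1.6]{JL}.

Identify $(Q^+)^2$ with $Q$, and restrict to the pairs in which $g$ is the multiplication by $\alpha$.
Then $Q\ot_{Q^+}Q$ is the orthogonal sum of two copies of $Q$, on which $\alpha$ acts by $1$ and by $\alpha/\alpha^*$.
Rescaling the additive character, we can arrange that the form on the second copy is the given one.

On the Heisenberg group of the first copy, $\alpha$ acts through a character of $Q_\A$, that is, through an element $\beta(\alpha)\in Q^\vee_\A$.
The component of $\beta(\alpha)$ at a place of $Q^+$ depends only on the component of $\alpha$ there, does so continuously, and vanishes if the place is split.
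For $\alpha\in Q^*$ we have $\beta(\alpha)\in Q^\vee$, hence $\beta(\alpha)=0$. By weak approximation, $\beta=0$.
So our operators commute with the first Heisenberg group, and they come from the required representation on the second tensor factor.
\end{proof}

\begin{proof}[Proof of Proposition \ref{norm-prop}]
The places of degree one have density one among the places of $K_0$, which gives uniqueness.

Conjugation by $\delta(a)$ defines an action of $K_{0,\A}^*$ on $H$. Consider the decomposition \eqref{idem-eq} for $e$.
The action is trivial over $(1-e)V(1-e)$, and it is implemented by natural operators over $V_+\oplus V_-$.
The remaining summand $eVe$ is a module over $K_0\ot_{F_0}K_0$. It has no diagonal component, since $J\cap L=\fm L\sub I$.
By \eqref{inv-eq}, $b(\la x,y)=b(x,\la^*y)$, where $*$ is the permutation of the factors.
Away from the diagonal, $K_0\ot K_0$ is a product of $*$-stable algebras $Q$, each of them quadratic \'etale over its field of invariants.
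Diagonalizing the resulting skew-hermitian forms, we write $eVe$ as an orthogonal sum of spaces $Q$ as in Lemma \ref{torus-lem}, on which $a$ acts through $\alpha=a\ot1$.

For each such summand, compare its preimage in $H$ with $H_Q$.
The isomorphisms between these two central extensions form a torsor over $Q^\vee_\A$, and those compatible with the splittings over $Q$ form a torsor over $Q^\vee$.
(They exist because the difference of the two extensions is a commutative group.)
As in Lemma \ref{adapted-lem}, $z$ fixes a unique isomorphism, which is therefore compatible with the splittings and $K_{0,\A}^*$-equivariant.

Taking the tensor product over all summands, we get a representation $\om^\natural$ of $K_{0,\A}^*$ on $\om_H$ which implements the action on $H$, and in which $K_0^*$ preserves $\ev$.
Let $w$ have degree one. Then $K_{0,w}\ot_{F_{0,v}}K_{0,w}$ has only the diagonal component.
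So for a place $u$ of $Q$ over $w$, the place $u^*$ is not over $w$; in particular, $u$ is split.
Thus, on each summand $K_{0,w}^*$ acts by the natural operators attached to the weight spaces of weights $0,\pm1$.
The equivariant liftings of the spaces of weights $\pm1$ are unique, so $\om^\natural(a)=\nat(\delta(a))$ for $a\in K_w^*$.

For any choice of $\om_\fd$ we have $\om_\fd(\delta(a))=\mu(a)\om^\natural(a)$, where $\mu$ is a unitary character of $K_\A^*/K^*$.
For $a\in1+\fm K_\A$ we get $\mu(a)=\theta(\delta(a))=\chi(a)$. So $\chi/\mu$ is a character of $K_{0,\A}^*/K_0^*$, and we twist $\om_\fd$ by $(\chi/\mu)\circ\det$.
\end{proof}

\subsection{Spherical vectors and Hecke operators}\label{sph-sec}

A {\it simple divisor} $x$ at $v$ is given by an equation $t_x\in\OO_v$ lifting a uniformizer of $F_{0,v}$.
The corresponding Hecke operator is $T_xf=\sum_g gf$, where $g$ runs through $\cK_v\diag(t_x,1,\ldots,1)\cK_v/\cK_v$.

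Let $\Pi=\Theta_\fd(\si)$ be any automorphic representation, so that $\ov R=M_m(D)$.
The representations $\om_\fd$ and $\si$ are restricted tensor products of local representations $\om_v$ and $\si_v$.
Set $\cR_v=R_v\cap M_n(\OO_v)$ and $\cJ_v=J_v\cap\cR_v$. For almost all $v$ these are the standard lattices, and the image of $\cJ_v$ in $V_v$ is self-dual.
Hence, for almost all $v$, the $(1+\cJ_v)$-invariants in $\om_v$ form a line, and the $\cR_v^*$-invariants in $\om_v\ot\si_v$ are spanned by one vector $u_v$. We get
$$\Pi={\bigotimes_v}'\,\Pi_v,\qquad \Pi_v=\ind_{R_v^*}^{\GL_n(F_v)}(\om_v\ot\si_v).$$
The restricted product is taken with respect to the spherical vectors $\phi_v$ that are supported on $R_v^*\cK_v$ and satisfy $\phi_v(1)=u_v$.
We define $\la_x\in\C$ by
$$(T_x\phi_v)(1)=\la_xu_v.$$
If $\Pi$ is Hecke-finite, then $\Pi_v^{\cK_v}=\C\phi_v$ for almost all $v$, and $\la_x$ is the eigenvalue of $T_x$.

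\begin{prop}\label{Hecke-prop}
For almost all $v$ and all simple divisors $x$ at $v$, the following holds.

\noindent
(i) One has $\la_x=0$, unless $D$ is a field of degree $n/m$ over $F_0$.

\noindent
(ii) If $\fd$ is the spectral leaf of $(K,\chi)$ and $\om_\fd=\om_\chi$, then
$$\la_x=q_v^{d/2}\sum_w\chi_w(t_x)a_w(\si),\qquad d=\frac{\len R+\len I}{n}-2N+1.$$
Here $w$ runs through the places of degree one over $v$, $a_w(\si)$ is the sum of the Satake parameters of $\si_w$, and $\len$ is the length over $F$.
\end{prop}

\begin{proof}
Set $\Delta=R_v^*\cap\cK_v\diag(t_x,1,\ldots,1)\cK_v$. Then $\la_xu_v=\sum_{g\in\Delta/\cR_v^*}gu_v$.

\noindent
(i) Let $F_1$ be the center of $D$, let $[D:F_1]=r^2$, and let $s$ be the length of the $R$-module $F_0^n$.
The determinant of $g\in R_v^*$ acting on $F_{0,v}^n$ is $\Nm_{F_1/F_0}(\operatorname{Nrd}\ov g)^{rs}$.
For $g\in\Delta$ this determinant has valuation $1$. So $\Delta$ is empty unless $r=s=1$.

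\noindent
(ii) We can assume that $\cR_v$ contains the $e_w$, and that its image in $\ov R_v=\prod_{w|v}M_m(K_{0,w})$ is the ring of integer matrices.
We claim that $\Delta$ is the disjoint union, over the places $w|v$ of degree one, of the double cosets $\cR_v^*\delta_w\cR_v^*$, where $\delta_w=t_xe_w+1-e_w$.
Indeed, any $g\in\Delta$ lies in $\cR_v$. By the computation in (i) and the Cartan decomposition, we can modify $g$ within its double coset so that $g\equiv\delta_w \bmod\cJ_v$, for a unique $w$ of degree one.
Then $(1-e_w)g(1-e_w)$ is a unit in $(1-e_w)\cR_v(1-e_w)$. Row and column operations in $\cR_v$ bring $g$ to the form $ae_w+1-e_w$, where $a\in e_w\cR_ve_w=\OO_v$.
Comparing cokernels, we get $a\in t_x\OO_v^*$, which proves the claim.

The contribution of $w$ to $\la_x$ is the number of cosets in $\cR_v^*\delta_w\cR_v^*$, multiplied by the normalized spherical matrix coefficients of $\si_v$ and of $\om_v$ at $\delta_w$.
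The number of cosets is the corresponding number for $\GL_m(K_{0,w})$, multiplied by
$$[\cJ_v:\cJ_v\cap\delta_w\cJ_v\delta_w^{-1}]=q_v^{i},\qquad i=\len_{F_v}e_wJ_v(1-e_w).$$
The number of cosets for $\GL_m$, multiplied by the matrix coefficient of $\si_v$, is the classical eigenvalue $q_v^{(m-1)/2}a_w(\si)$.
In the model $\om'\ot\cS(V_-)$, the spherical vector of $\om_v$ has the characteristic function of a lattice as its second factor.
So by Proposition \ref{norm-prop}, the matrix coefficient of $\om_v$ is $\chi_w(t_x)q_v^{-j/2}$, where $j=\dim e_wV_v(1-e_w)$.

For a left $L$-module $M$ of finite length we have $\len_{F_v}e_wM_v=(\len M)/n$, as one checks on the simple module $F_0^n$.
Also, $e_wJ_ve_w=e_wI_ve_w=\fm F_v$. Hence
$$i=(\len J)/n-(N-1),\qquad j=(\len J-\len I)/n.$$
Since $\len R=\len J+mn$, we get $m-1+2i-j=d$.
\end{proof}

\begin{prop}\label{adm-prop}
If $\fd$ is spectral, then $\Pi$ is admissible, and $\Pi_v^{\cK_v}=\C\phi_v$ for almost all $v$.
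\end{prop}

\begin{proof}
Let $\cK\sub\GL_n(F_v)$ be a compact open subgroup. For a member $(R,I,\theta)$ of the chain, let $\Sigma(\theta)$ be the set of $g\in\GL_n(F_v)$ such that $\theta$ is trivial on
$(1+I_v)\cap g\cK g^{-1}$. We claim that $\Sigma(\theta)$ is a finite union of double cosets $R_v^*g\cK$, and that for almost all $v$ and $\cK=\cK_v$ it equals $R_v^*\cK_v$.
This implies the proposition, because vectors in $\Pi_v^\cK$ are supported on the set $\Sigma(\theta)$ of the leaf, and $\om_v\ot\si_v$ is admissible.

We pass from $(R,I,\theta)$ to its successor $(R',I^+,\theta')$. Let $B$ be given by \eqref{B-eq} with $\theta_1=\theta_2=\theta'$; it factors through $R/\fm R$. For $h\in R_v^*$ we have
$$\theta'(h(1+y)h^{-1})=\theta'(1+y)\,\psi(o(h)(y)),\qquad\text{where } o(h)(y)=B(h,yh^{-1}).$$
Let $\bG\supset\bG'$ be the unit groups of $R/\fm R\supset R'/\fm R$, viewed as smooth connected algebraic groups over $F_0$.
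Then $o:\bG\to W^\vee$ is an orbit map for an affine action of $\bG$, with scheme-theoretic stabilizer $\bG'$.
The rank of $\bG$ is at most $n$, while $\bG'$ contains the unit group of $L/\fm L$, which has rank $n$. So $\bG'$ contains a maximal torus of $\bG$.
Over an algebraic closure, a Borel subgroup containing this torus has the same orbit as its unipotent radical, and the latter orbit is closed by the Kostant--Rosenlicht theorem.
Since the flag variety is complete, the $\bG$-orbit is closed as well. Thus, $o:\bG'\backslash\bG\to W^\vee$ is a closed embedding.

The morphism $\bG\to\bG'\backslash\bG$ is smooth, so $R'^*_v\backslash R_v^*$ is open and closed in $(\bG'\backslash\bG)(F_{0,v})$. Hence $o:R'^*_v\backslash R_v^*\to W_v^\vee$ is proper.
Now spread out over an open subset of $C_0$, and apply Lang's theorem to $\bG'$ together with Hensel's lemma.
We see that for almost all $v$, if $o(h)$ lies in the standard lattice then $h\in R'^*_v\cR_v^*$.

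We have $\Sigma(\theta')\sub\Sigma(\theta)=\bigcup_iR_v^*g_i\cK$. The condition $hg_i\in\Sigma(\theta')$ prescribes the character $\psi\circ o(h)$ on an open subgroup of $W_v$,
so it confines $o(h)$ to a compact set. For almost all $v$ and $\cK=\cK_v$ we have only $g_i=1$, and the condition says that $o(h)$ is in the standard lattice. This proves the claim for $\theta'$.
\end{proof}

\subsection{Global picture}\label{global-sec}

We need one more fact, which allows us to recover $(K,\chi)$ from the dependence of $\la_x$ on $x$.
For each $v$, fix a lifting $t\in\OO_v$ of a uniformizer, and equip the compact set $P_v=t+(\fm F_v\cap\OO_v)$ with a translation-invariant measure.

\begin{lemma}\label{orth-lem}
Let $\chi$ and $\chi'$ be regular characters for the covers $K$ and $K'$. For almost all $v$, and for places $w$ of $K$ and $w'$ of $K'$ of degree one over $v$,
the functions $\chi_w$ and $\chi'_{w'}$ on $P_v$ are orthogonal, unless there is an isomorphism $K\simeq K'$ which identifies $w$ with $w'$ and $\chi|_{1+\fm K_\A}$ with $\chi'|_{1+\fm K'_\A}$.
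\end{lemma}

\begin{proof}
The powers of $\fm$ give a filtration on $X(K)$ with quotients $(\fm^i/\fm^{i+1})^\vee\ot K_0$, and pull-back by a norm map induces the natural inclusions on these quotients.
By induction on the filtration, for a Galois cover $K^\sharp\supset K$ we get $X(K)\simeq X(K^\sharp)^{\Gal(K^\sharp/K)}$.
Hence the stabilizer in $\Gal(K^\sharp/F)$ of a regular element of $X(K)$ is exactly $\Gal(K^\sharp/K)$.

The pair $(w,w')$ is a place $u$ of degree one of some local factor $K''$ of $K\ot_FK'$.
Set $\chi''=(\chi\circ\Nm_{K''/K})/(\chi'\circ\Nm_{K''/K'})$, so that $\chi''_u=\chi_w/\chi'_{w'}$.
If $\chi''$ is trivial on $1+\fm K''_\A$, then by the previous paragraph $K$ and $K'$ have the same image in $K''$, and we are in the excluded case.

Otherwise, let $i\ge1$ be maximal such that $\chi''$ is nontrivial on $1+\fm^iK''_\A$. There it is given by a nonzero element of $(\fm^i/\fm^{i+1})^\vee\ot K_0''$.
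So for almost all $u$, the map $y\mapsto\chi''_u(1+y/t)$ is a nontrivial character of $\fm^iF_v\cap\OO_v$.
For $y$ in this group and $a\in P_v$ we have $\chi''_u(a+y)=\chi''_u(a)\chi''_u(1+y/t)$. Hence the integral of $\chi''_u$ over $P_v$ vanishes.
\end{proof}

Fix a prime $\ell\ne p$ and an isomorphism $\ov{\mathbb Q}_\ell\simeq\C$.
A {\it parameter} of rank $n$ is a triple $(K,\chi,\rho)$, where $K$ is a cover of degree $n/m$, $\chi$ is a regular unitary character of $K_\A^*/K^*$, and $\rho$ is an irreducible
$m$-dimensional $\ell$-adic representation of the Weil group of $K_0$, unramified almost everywhere and with unitary determinant.
We consider parameters up to isomorphism and up to the equivalence $(K,\chi\nu,\rho)\sim(K,\chi,\rho\ot\nu)$, where $\nu$ is a unitary character of $K_{0,\A}^*/K_0^*$.

By the theorem of L.~Lafforgue \cite{Laf}, such $\rho$ correspond bijectively to the unitary cuspidal automorphic representations $\si_\rho$ of $\GL_m(K_{0,\A})$.
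For almost all $w$, the Satake parameters of $\si_\rho$ are the eigenvalues of $\rho(\Fr_w)$, and they have absolute value $1$. Using the spectral leaf of $(K,\chi)$, we set
$$\Pi(K,\chi,\rho)=\ind_{G_R}^{\GL_n(\A)}(\om_\chi\ot\si_\rho).$$
By the uniqueness in Proposition \ref{norm-prop}, this depends only on the class of the parameter.
We call a Hecke-finite automorphic representation {\it nondegenerate} if for infinitely many $v$ there is a simple divisor $x$ at $v$ with $\la_x\ne0$.

\begin{theorem}\label{main-thm2}
Let $C$ be any nilpotent extension of $C_0$, and let $n\ge1$.

\noindent
(i) For every parameter of rank $n$, $\Pi(K,\chi,\rho)$ is an admissible, cuspidal, nondegenerate automorphic representation.
For almost all $v$, the spherical vectors in its local component form a line, and for every simple divisor $x$ at $v$ the operator $T_x$ acts on this line by
$$\la_x=q_v^{d/2}\sum_{w|v,\ K_w=F_v}\chi_w(t_x)\tr\rho(\Fr_w),$$
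with $d$ as in Proposition \ref{Hecke-prop}. In particular, $|\la_x|\le nq_v^{d/2}$.

\noindent
(ii) If two parameters give the same eigenvalues $\la_x$ for almost all $v$ and all $x$ at $v$, then they are equivalent.

\noindent
(iii) Every nondegenerate Hecke-finite automorphic representation occurs in $\cS_\xi$ with multiplicity one.

\noindent
(iv) If $p\nmid n$, then $(K,\chi,\rho)\mapsto\Pi(K,\chi,\rho)$ is a bijection from the classes of parameters of rank $n$ to the isomorphism classes of nondegenerate Hecke-finite
automorphic representations of $\GL_n(\A)$.
\end{theorem}

\begin{proof}
(i), (ii) Apart from nondegeneracy, (i) follows from Corollary \ref{mult-cor} and Propositions \ref{HF-prop}, \ref{Hecke-prop} and \ref{adm-prop}.

By the Rankin--Selberg theory, for two representations $\rho,\rho'$ attached to the same $K$, the series
\begin{equation}\label{RS-eq}
\sum_w\tr\rho(\Fr_w)\,\ov{\tr\rho'(\Fr_w)}\,q_w^{-s}
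\end{equation}
is unbounded as $s\to1^+$ if and only if $\rho\simeq\rho'$. We can restrict the sum to places of degree one, since almost all the other places satisfy $q_w\ge q_v^2$.
In particular, $\tr\rho(\Fr_w)\ne0$ for infinitely many $w$ of degree one.

By Lemma \ref{orth-lem} and the last assertion of Proposition \ref{cover-prop}, for almost all $v$ the functions $\chi_w$ on $P_v$ are pairwise orthogonal.
So $q_v^{d/2}\tr\rho(\Fr_w)$ is the coefficient of the orthogonal projection of the function $t_x\mapsto\la_x$ onto $\chi_w$. This proves nondegeneracy.

Suppose that $(K',\chi',\rho')$ gives the same eigenvalues. If the pairs $(K,\chi|_{1+\fm K_\A})$ and $(K',\chi'|_{1+\fm K'_\A})$ were not isomorphic, then by Lemma \ref{orth-lem}
almost all these projections would vanish, which is not the case. So, up to equivalence, $K'=K$ and $\chi'=\chi$.
Then $\tr\rho(\Fr_w)=\tr\rho'(\Fr_w)$ for almost all $w$ of degree one, and \eqref{RS-eq} gives $\rho\simeq\rho'$.

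\noindent
(iii) By Corollary \ref{mult-cor}, the representation has the form $\Theta_\fd(\si)$ with $\ov R=M_m(D)$.
By Proposition \ref{Hecke-prop}(i), $D$ is a field of degree $n/m$, so the multiplicity is one.

\noindent
(iv) If $p\nmid n$, the field $D$ in (iii) is separable over $F_0$, so $\fd$ is spectral.
By Proposition \ref{cover-prop}, it comes from a cover $K$ and a regular element of $X(K)$.
The group $(1+\fm K_\A)/(1+\fm K)$ is a compact subgroup of $K_\A^*/K^*$, so this element extends to a unitary character $\chi$ of $K_\A^*/K^*$.
Then $\om_\fd$ is a twist of $\om_\chi$ by a character of the determinant, and $\Theta_\fd(\si)\simeq\Pi(K,\chi,\rho)$ for some $\rho$.
This proves surjectivity. Injectivity follows from (ii).
\end{proof}

\begin{remark}
For $C=C_0$ only $K=F$ has a regular character, and the statement reduces to the theorem of \cite{Laf} used above.
For a curve over $k[\eps]/(\eps^2)$, the successors of $(M_n(F),0,1)$ are given by the matrices of differentials $\eta$, as in \cite{BKP}.
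If the characteristic polynomial of $\eta$ is irreducible and separable, the successor is already a spectral leaf, with $R=K+\eps M_n(F)$, $V=0$, $m=1$ and $d=2n-2$.
For $n=2$ this is the $\GL_2$ version of the summands studied in \cite{KP}.
If $\eta$ is regular nilpotent and $n\ge2$, then $\ov R=F_0$ for all the leaves over $\eta$, so the Hecke-finite representations found there in \cite{BKP} and \cite{Wong} are degenerate.
Degenerate representations are covered by Theorem \ref{main-thm1} and Corollary \ref{mult-cor}, but we do not give a closed description of their leaves.
\end{remark}

\end{document}
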